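\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\meas}{meas}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}

\title[Systems of forms of linear rational rank]{The Hardy--Littlewood formula for systems of forms of linear rational rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

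\begin{document}

\begin{abstract}
The theorems of Birch and Schmidt count the integer zeros of $r$ forms of degree $d$, provided that every non-trivial rational linear combination of the forms has large rank. The rank they require grows like $r^2$. We prove that rank greater than $d(2d-1)2^d r$ is enough, with no condition on the real or complex combinations. Here the rank of a form is the codimension of its singular locus. The order of growth in $r$ is optimal. It follows that Schmidt's theorem for forms of equal degree holds with an $h$-invariant linear in $r$, and that the same rank bound works over every number field, whatever its degree. We also improve Schmidt's condition for forms of differing degrees.
\end{abstract}

\maketitle

\section{Introduction}

In 1962 Birch \cite{Birch} used the circle method to count the integer zeros of a system of $r$ forms of degree $d$. His theorem applies when the locus where the Jacobian matrix drops rank has codimension greater than $(d-1)2^{d-1}r(r+1)$. Schmidt \cite{Schmidt} replaced this geometric hypothesis by an arithmetic one, which only involves the \emph{rational} linear combinations of the forms. When such a hypothesis fails, the failure is witnessed by a degenerate form defined over $\Q$, and this is what allows one to study arbitrary systems. Schmidt's bound is again quadratic in $r$. The purpose of this paper is to determine the correct order of growth.

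We begin with the definitions.

\begin{defn}
Let $g$ be a form of degree $d\geq 2$ in $n$ variables over a subfield of $\CC$. Its \emph{rank} is
$$\rk(g)=n-\dim\{x\in\CC^n \mid \nabla g(x)=0\}.$$
If $g$ has rational coefficients, its \emph{$h$-invariant} $h(g)$ is the least $h$ such that $g$ is a sum of $h$ products of two rational forms of positive degree. For a system $f=(f_1,\dots,f_r)$ of rational forms of degree $d$ we set
$$\rho(f)=\min_{b\in\Q^r\setminus\{0\}}\rk(b\cdot f),\qquad h(f)=\min_{b\in\Q^r\setminus\{0\}}h(b\cdot f),$$
and we call $\rho(f)$ the \emph{rational rank} of $f$.
\end{defn}

\begin{defn}\label{DefHL}
Let $F_1,\dots,F_R\in\Z[x_1,\dots,x_n]$ have degrees $d_1,\dots,d_R\geq 2$ and leading forms $f_1,\dots,f_R$, and put $w=d_1+\dots+d_R$. A box $\mathcal B\subseteq[-1,1]^n$ is \emph{admissible} if its sides have length at most $1$. We say that $F$ \emph{satisfies the Hardy--Littlewood formula} if there is $\eta>0$ such that for every admissible box
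$$\#\{x\in\Z^n\cap P\mathcal B \mid F(x)=0\}=\mathfrak S\,\mathfrak J\,P^{n-w}+O(P^{n-w-\eta}),$$
where the singular series $\mathfrak S$ and the singular integral $\mathfrak J$ (see Section \ref{SecHL}) converge absolutely and have the following properties: $\mathfrak S>0$ if $F$ has a non-singular zero in $\Z_p^n$ for every prime $p$, and $\mathfrak J>0$ if $f$ has a non-singular zero in the interior of $\mathcal B$.
\end{defn}

For $r$ forms of degree $d$, Schmidt proved the formula when $h(f)\gg_d r^2$. Dietmann \cite{Dietmann} and Schindler \cite{Schindler} proved it when
\begin{equation}\label{EqDS}
\rho(f)>(d-1)2^{d-1}r(r+1).
\end{equation}

Bounds linear in $r$ were first obtained by Rydin Myerson, for $d=2$ in \cite{RM2}, for $d=3$ in \cite{RM3}, and for sufficiently general systems of higher degree in \cite{RMd}. Kim and Yeon \cite{KY} have recently improved the constant for smooth systems of quadratic forms. In all these results every non-trivial \emph{real} combination of the forms has large rank. This is much more restrictive than a lower bound for $\rho(f)$. For instance, a non-singular form in $s$ variables over a real number field of degree $r$ gives, by restriction of scalars, $r$ forms with $\rho(f)=sr$, and some real combination of them has rank only $s$. For general systems over number fields, the bounds that are independent of the field, due to Skinner \cite{Skinner} and to Frei and Madritsch \cite{FM}, are quadratic in the number of forms.

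We show that a linear bound for the rational rank suffices in every degree. Put
$$c_d=d(2d-1)2^d.$$

\begin{thm}[Theorem \ref{ThmMain} and Corollary \ref{CorH}]\label{ThmA}
Let $F_1,\dots,F_r$ be integer polynomials of degree $d\geq2$ with leading forms $f$.
\begin{itemize}
\item[(1)] If $\rho(f)>c_d\,r$, then $F$ satisfies the Hardy--Littlewood formula.
\item[(2)] The same holds if $h(f)>c'_d\,r$, where $c'_d$ depends only on $d$.
\end{itemize}
\end{thm}

For all $d$ and $r$ there are systems with $\rho(f)=2(d-1)r$ and $h(f)\geq(d-1)r$ for which the formula fails (Proposition \ref{PropSharp}). Hence the dependence on $r$ in Theorem \ref{ThmA} is optimal up to a factor depending on $d$. Because the bound is exactly linear, it is unchanged by restriction of scalars.

\begin{thm}[Theorem \ref{ThmNF}]\label{ThmB}
Let $K$ be a number field and let $f_1,\dots,f_r$ be forms of degree $d\geq 2$ over $K$. Suppose that $\rk(b\cdot f)>c_d\,r$ for all $b\in K^r\setminus\{0\}$. Then the zeros of $f$ in the ring of integers of $K$ are counted by the Hardy--Littlewood formula. In particular, if $f$ has a non-singular zero over every completion of $K$, then it has a non-trivial zero over $K$.
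\end{thm}

Now suppose that there are $r_d$ forms of degree $d$ for $2\leq d\leq D$, and $R$ forms in total. Schmidt's theorem asks that the forms of degree $d$ have $h$-invariant $\gg_D r_dR$; see also the work of Browning and Heath-Brown \cite{BHB}. We obtain a condition which is linear in each $r_d$ separately and does not involve the forms of higher degree.

\begin{thm}[Theorem \ref{ThmMixed}]\label{ThmC}
There is a constant $C(D)$ with the following property. Suppose that, whenever $r_d>0$, the leading forms of degree $d$ have rational rank at least
$$C(D)\,r_d\,(1+r_2+\dots+r_{d-1}).$$
Then the system satisfies the Hardy--Littlewood formula.
\end{thm}

We do not claim that Theorem \ref{ThmC} is optimal.

\begin{question}
In Theorem \ref{ThmC}, is rational rank $\gg_D R$ in each degree sufficient?
\end{question}

Our main estimate, Theorem \ref{ThmLevel}, bounds the measure of the set of $\alpha$ for which the exponential sum of $\alpha\cdot f$ is large. As in the work of M\"uller \cite{Muller} and Rydin Myerson \cite{RM2}, we compare two points of this set. They consider two points that are close to each other, and this is where real combinations of the forms enter. We consider two points that differ by $a/q$, where $q$ is one large prime. The possible vectors $a\in\F_q^r$ then lie on an algebraic variety, whose tangent spaces are annihilated by the values of a multilinear map at critical points. We produce many critical points with small integer coordinates, and the rational rank forces the corresponding values to span $\Q^r$. A non-zero integer determinant of small size cannot be divisible by a high power of $q$, so the variety has small dimension.

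The tangent space computation is the classical one from projective duality. Heath-Brown \cite{HB} used tangent spaces in a related way to count the members of small rank in a system of quadratic forms over a finite field. Lemmas \ref{LemMany} and \ref{LemSpan} adapt to boxes the arguments of Lovett \cite{Lovett} on the bias of multilinear forms over finite fields.

The paper is arranged as follows. Section \ref{SecPre} fixes the notation and collects the facts we need on Weyl's inequality. Section \ref{SecLevel} contains the main estimate. We prove Theorem \ref{ThmA} in Section \ref{SecHL}, and Theorems \ref{ThmB} and \ref{ThmC} in Section \ref{SecExt}.

\section{Notations and preliminaries}\label{SecPre}

We write $e(t)=e^{2\pi it}$ and $\TT=\R/\Z$. For a real vector $x$, we denote by $|x|$ its supremum norm and by $\|x\|$ its distance to the nearest integer vector in that norm. A box is a product of bounded intervals. The letter $\eps$ denotes an arbitrarily small positive number, and $P\geq 2$. Implied constants may depend on the polynomials and on $\eps$. They never depend on the boxes or on the parameters $P,Q,X,\delta,\alpha,q,\ell,a,b$.

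In Sections \ref{SecPre} and \ref{SecLevel} we fix linearly independent integer forms $f_1,\dots,f_r$ of degree $d\geq 2$ in $n$ variables. We write $\rho=\rho(f)$, so that $1\leq\rho\leq n$.

\subsection{Multilinear forms}
Let $\Gamma\colon(\Z^n)^d\to\Z^r$ be the symmetric multilinear map with $\Gamma(x,\dots,x)=d!\,f(x)$. For a vector $a$ of length $r$ over any commutative ring, put $\Gamma_a=a\cdot\Gamma$. Given $u=(u_1,\dots,u_{d-1})$, we write $\Gamma_a(u,\cdot)$ for the vector with coordinates $\Gamma_a(u_1,\dots,u_{d-1},e_j)$, where $e_1,\dots,e_n$ is the standard basis. We refer to the $u_k$ as the \emph{blocks} of $u$, and we set
$$Y_a=\{u\in\A^{(d-1)n} \mid \Gamma_a(u,\cdot)=0\}.$$

We will use the following standard consequence of B\'ezout's theorem.
\begin{itemize}
\item[$(*)$] Over any field, an algebraic subset of $\A^N$ of dimension at most $k$, defined by equations of degree at most $E$, has $O_{N,E}((\#A)^k)$ points with all coordinates in a given finite set $A$.
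\end{itemize}

\begin{lemma}\label{LemY}
Let $b\in\Z^r\setminus\{0\}$.
\begin{enumerate}
\item For $X\geq1$, the set $Y_b$ has $O(X^{(d-1)n-\rho})$ integer points with $|u|<X$.
\item There is a non-zero integer $g\ll|b|^{O(1)}$ such that $\#Y_b(\F_\ell)\ll\ell^{(d-1)n-\rho}$ for every prime $\ell\nmid g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $Y_b(\CC)$ is a cone, so each of its components meets the diagonal $u_1=\dots=u_{d-1}$, which has codimension $(d-2)n$. Since $\Gamma_b(x,\dots,x,\cdot)=(d-1)!\,\nabla(b\cdot f)(x)$, the intersection has dimension at most $n-\rho$. Therefore $\dim Y_b(\CC)\leq(d-1)n-\rho$, and (1) follows from $(*)$.

The projectivizations of the cones $Y_a$ are the fibres of a projective morphism to $\A^r_\Z$. By semicontinuity of the fibre dimension, the points $a\in\A^r_\Z$ with $\dim Y_a>(d-1)n-\rho$ form a closed subset. Let $g_1,\dots,g_s$ be integer polynomials defining it. By the first paragraph, $g=g_i(b)$ is non-zero for some $i$. If $\ell\nmid g$, then $Y_b$ has dimension at most $(d-1)n-\rho$ over $\F_\ell$, and $(*)$ gives (2).
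\end{proof}

\subsection{Exponential sums}
For $\alpha\in\TT^r$ we define
$$S^*(\alpha;P)=\sup_{B,\,g}\Big|\sum_{x\in B\cap\Z^n}e(\alpha\cdot f(x)+g(x))\Big|,$$
where $B$ runs over the boxes with sides at most $P$ and $g$ runs over the real polynomials of degree less than $d$. An integer translation only changes $g$, so we may assume $B\subseteq[0,P+1]^n$. In particular $S^*$ is continuous in $\alpha$. We also set
$$M(\alpha;X,\theta)=\#\{u\in(\Z^n)^{d-1} \mid |u|<X,\ \|\Gamma_\alpha(u,\cdot)\|<\theta\}.$$

The next lemma is the usual pigeonhole step in Weyl's inequality. We need it with lower order terms allowed.

\begin{lemma}\label{LemPigeon}
Let $\Phi=(\Phi_1,\dots,\Phi_n)\colon(\Z^n)^{d-1}\to\R^n$ be affine in each block. Suppose that its part which is linear in every block is $\Gamma_\alpha(u,\cdot)$. Then for $X\geq2$,
$$\sum_{|u|\leq2X}\ \prod_{j=1}^n\min(X,\|\Phi_j(u)\|^{-1})\ll X^{n+\eps}M(\alpha;X,X^{-1}).$$
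\end{lemma}

\begin{proof}
Cut $\TT^n$ into cubes $\Omega$ of side $1/\lceil2^dX\rceil$, and cover the range of $u$ by $O(1)$ products $B_1\times\dots\times B_{d-1}$ of cubes of side $X/2$. We claim that at most $M(\alpha;X,X^{-1})$ points $u$ of such a product satisfy $\Phi(u)\in\Omega$.

Fix all blocks except $u_1$. If there is a solution $u_1^0$, then $u_1\mapsto u_1-u_1^0$ maps the solutions injectively to points of $B_1-B_1$ at which the part of $\Phi$ linear in $u_1$ lies in $\Omega-\Omega$. So the count does not decrease when we replace $B_1$ by $B_1-B_1$, $\Phi$ by this linear part, and $\Omega$ by $\Omega-\Omega$. After doing this for each block in turn, we are left with points satisfying $|u|<X$ and $\|\Gamma_\alpha(u,\cdot)\|<X^{-1}$. This proves the claim.

The lemma follows because
$$\sum_\Omega\ \sup_{t\in\Omega}\ \prod_{j=1}^n\min(X,\|t_j\|^{-1})\ll(X\log X)^n.$$
\end{proof}

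\subsection{Known results on Weyl's inequality}
We first recall Davenport's shrinking lemma.

\begin{lemma}[{\cite[Lemma 12.6]{Davenport}}]\label{LemShrink}
Let $L$ be a real symmetric $n\times n$ matrix and let $A>1$. Let $N(Z)$ be the number of pairs $(v,v')\in\Z^n\times\Z^n$ with $|v|<ZA$ and $|Lv-v'|<Z/A$. If $0<Z_1\leq Z_2\leq1$, then $N(Z_2)\ll_n(Z_2/Z_1)^nN(Z_1)$.
\end{lemma}

The following two statements are due to Birch \cite{Birch} and to Dietmann \cite{Dietmann} and Schindler \cite{Schindler}, respectively. We include the short proofs, since we need them for $S^*$.

\begin{lemma}\label{LemWeyl}
For $1\leq X\leq P$ we have
$$\big(P^{-n}S^*(\alpha;P)\big)^{2^{d-1}}\ll P^\eps X^{-(d-1)n}M(\alpha;X,X^{d-1}P^{-d}).$$
\end{lemma}

\begin{proof}
Weyl differencing $d-1$ times removes the lower order terms and gives
$$\big(P^{-n}S^*(\alpha;P)\big)^{2^{d-1}}\ll P^{-dn}\sum_{|u|\leq P}\ \prod_{j=1}^n\min(P,\|\Gamma_\alpha(u,e_j)\|^{-1}).$$
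By Lemma \ref{LemPigeon} this is $\ll P^{-(d-1)n+\eps}M(\alpha;P,P^{-1})$. For $k=1,\dots,d-1$ in turn, apply Lemma \ref{LemShrink} to the block $u_k$, with the other blocks fixed and with
$$Z_2=(X/P)^{(k-1)/2},\qquad Z_1=Z_2X/P,\qquad A=P/Z_2.$$
Each step costs a factor $O((P/X)^n)$, and together they give the stated bound.
\end{proof}

\begin{lemma}\label{LemPoint}
Let $\lambda=\rho/((d-1)2^{d-1}r)$ and $1\leq Q\leq P$. Either there is a positive integer $q\leq Q$ with $\|q\alpha\|\leq QP^{-d}$, or $S^*(\alpha;P)\ll P^{n+\eps}Q^{-\lambda}$.
\end{lemma}

\begin{proof}
Let $X=cQ^{1/((d-1)r)}$, where $c\in(0,1)$ is a small constant. If $X<1$ the bound is trivial. Otherwise consider the vectors $\Gamma(u,e_j)\in\Z^r$, for $1\leq j\leq n$ and $u$ counted by $M(\alpha;X,X^{d-1}P^{-d})$.

If they span $\Q^r$, choose $r$ independent ones and let $q$ be the absolute value of their determinant. Then $q\ll X^{(d-1)r}$, and Cramer's rule gives $\|q\alpha\|\ll X^{(d-1)r}P^{-d}$. For $c$ small enough this is the first alternative. If they do not span $\Q^r$, then all these $u$ lie in $Y_b$ for some $b\in\Z^r\setminus\{0\}$. The second alternative then follows from Lemmas \ref{LemY}(1) and \ref{LemWeyl}.
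\end{proof}

\section{Critical points and large values}\label{SecLevel}

In this section we bound the measure of the set on which $S^*$ is large. The main work is to count the vectors $a$ modulo a prime for which $Y_a$ has many small points.

\begin{defn}
For $x=(x_1,\dots,x_d)$, let $\hat x_k$ be the tuple obtained by omitting the block $x_k$. We say that $x$ is \emph{critical} for $a$ if
$$\Gamma_a(\hat x_k,\cdot)=0\qquad\text{for }k=1,\dots,d,$$
that is, if all partial derivatives of $\Gamma_a$ vanish at $x$.
\end{defn}

\begin{example}
Let $d=2$, so that $\Gamma_a$ is a symmetric matrix. Then $(x_1,x_2)$ is critical when both blocks lie in the kernel of $\Gamma_a$. If $a$ moves in a direction $a'$ while the rank stays constant, then $\Gamma_{a'}(x_1,x_2)=0$ for all such pairs. So each critical point imposes the linear condition $a'\cdot\Gamma(x_1,x_2)=0$ on $a'$.
\end{example}

The same phenomenon occurs in every degree.

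\begin{lemma}\label{LemConormal}
Let $q$ be a prime and $0\leq j\leq r$. Let $A_j(q)$ be the set of $a\in\F_q^r$ such that the vectors $\Gamma(x)$, for $x\in(\F_q^n)^d$ critical for $a$, span a subspace of dimension at least $r-j$. Then $\#A_j(q)\ll q^j$.
\end{lemma}

\begin{proof}
We may assume $j<r$. Let $W$ be the locally closed subscheme of $\A_\Z^r\times(\A_\Z^{dn})^{r-j}$ formed by the tuples $(a,x^1,\dots,x^{r-j})$ such that each $x^i$ is critical for $a$ and the vectors $\Gamma(x^i)$ are linearly independent. Let $\pi$ be the projection to the coordinate $a$, so that $A_j(q)=\pi(W(\F_q))$.

Let $W'$ be an irreducible component of $W(\CC)$. By generic smoothness, $W'$ has a smooth point $(a,x^1,\dots,x^{r-j})$ at which the differential of $\pi$ has rank $\dim\overline{\pi(W')}$. For each $i$, the function $a\cdot\Gamma(x^i)=\Gamma_a(\hat x^i_d,x^i_d)$ vanishes identically on $W'$. Differentiate it along a tangent vector with first component $a'$. The terms coming from the variation of $x^i$ vanish because $x^i$ is critical, and we obtain
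$$a'\cdot\Gamma(x^i)=0\qquad(i=1,\dots,r-j).$$
These conditions on $a'$ are independent. Hence $\dim\overline{\pi(W')}\leq j$.

Thus the closure of $\pi(W_\Q)$ has dimension at most $j$. Let $V\subseteq\A^r_\Z$ be defined by integer equations for this closure. The scheme $W\setminus\pi^{-1}(V)$ is of finite type over $\Z$ and has empty generic fibre. So for all but finitely many $q$ we have $A_j(q)\subseteq V(\F_q)$, and also $\dim V_{\F_q}\leq j$. For these primes we conclude by $(*)$. The remaining primes are absorbed in the implied constant.
\end{proof}

For a prime $q$, a vector $a\in\Z^r$ and $X\geq2$, we now put
\begin{align*}
T(a,q;X)&=\#\{u\in(\Z^n)^{d-1} \mid |u|<X,\ \Gamma_a(u,\cdot)\equiv0\bmod q\},\\
\mathcal C(a,q;X)&=\{x\in(\Z^n)^d \mid |x|\leq2X,\ x\text{ is critical for }a\text{ modulo }q\}.
\end{align*}
No relation between the sizes of $X$ and $q$ is assumed.

\begin{lemma}\label{LemMany}
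If $T(a,q;X)\geq\sigma X^{(d-1)n}$, then $\#\mathcal C(a,q;X)\gg\sigma^dX^{dn}$, uniformly in $\sigma>0$.
\end{lemma}

\begin{proof}
Let $U$ and $U'$ be the sets of points of $(\Z^n)^d$ of norm at most $X$ and $2X$, respectively. Let
$$E_k=\{z\in U \mid \Gamma_a(\hat z_k,\cdot)\equiv0\bmod q\},$$
so that $\#E_k\gg\sigma X^{dn}$. For each $x\in U$ there are exactly $\prod_k\#E_k$ tuples $(y^1,\dots,y^d)\in(U')^d$ with $x+y^k\in E_k$ for all $k$. By averaging, we can fix $y^1,\dots,y^d$ so that the system
\begin{equation}\label{EqShift}
\Gamma_a(\hat x_k+\hat y^k_k,\cdot)\equiv0\bmod q\qquad(k=1,\dots,d)
\end{equation}
has $\gg\sigma^dX^{dn}$ solutions $x\in U$.

We remove the shifts one block at a time. Fix all blocks of $x$ except $x_i$. The congruence with $k=i$ does not involve $x_i$, and the one with $k\neq i$ is linear in $x_i+y^k_i$. Therefore, if $x_i^0$ is one solution, then for every solution $x_i$ the difference $x_i-x_i^0$ solves the system in which all the $y_i^k$ are replaced by $0$. So making this replacement, and enlarging the range of $x_i$ to $|x_i|\leq2X$, does not decrease the number of solutions. After doing so for $i=1,\dots,d$, the solution set of \eqref{EqShift} has become $\mathcal C(a,q;X)$.
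\end{proof}

The next lemma is where the rational rank is used.

\begin{lemma}\label{LemSpan}
Let $X$ be sufficiently large in terms of $f$. If the vectors $\Gamma(x)$ with $x\in\mathcal C(a,q;X)$ do not span $\Q^r$, then $\#\mathcal C(a,q;X)\ll X^{dn-\rho+\eps}$.
\end{lemma}

\begin{proof}
Write $\mathcal C=\mathcal C(a,q;X)$. The vectors $\Gamma(x)$ have integer entries of size $O(X^d)$. By Cramer's rule there is $b\in\Z^r\setminus\{0\}$ with $|b|\ll X^{d(r-1)}$ such that $\Gamma_b(x)=0$ for all $x\in\mathcal C$. The integer $g$ of Lemma \ref{LemY}(2) is $X^{O(1)}$, so it has $O(1)$ prime factors larger than $X/2$. As $X$ is large, there is a prime $\ell\nmid g$ with $X/2<\ell\leq X$.

We detect the congruences defining $\mathcal C$ with additive characters:
$$\#\mathcal C=\sum_{x\in\mathcal C}e\Big(\frac{\Gamma_b(x)}{\ell}\Big)
=\frac1{q^{dn}}\sum_{\xi\in(\F_q^n)^d}\ \sum_{|x|\leq2X}e\Big(\frac{\Gamma_b(x)}{\ell}+\frac1q\sum_{k=1}^d\Gamma_a(\hat x_k,\xi_k)\Big).$$
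Fix an integer representative of $\xi$ and write $x=(u,x_d)$. The phase is affine in $x_d$; let $\Phi(u)$ be its gradient with respect to $x_d$. The term with $k=d$ does not contribute to $\Phi$, and the term with $k<d$ does not involve $u_k$. Hence $\Phi$ is affine in each block, and its part which is linear in every block is $\Gamma_{b/\ell}(u,\cdot)$. Summing over $x_d$ and applying Lemma \ref{LemPigeon}, we get
$$\#\mathcal C\ll X^{n+\eps}M(b/\ell;X,X^{-1}).$$
Since $\ell\leq X$, every $u$ counted on the right satisfies $\Gamma_b(u,\cdot)\equiv0\bmod\ell$. Since $X<2\ell$, the number of such $u$ is $\ll\#Y_b(\F_\ell)\ll X^{(d-1)n-\rho}$.
\end{proof}

\begin{proposition}\label{PropCount}
Let $\eps>0$ and let $X$ be sufficiently large in terms of $f$ and $\eps$. For every prime $q$, the number of $a\in\F_q^r$ with
$$T(a,q;X)\geq X^{(d-1)n-\rho/d+\eps}$$
is $O(X^{dr})$.
\end{proposition}

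\begin{proof}
For such an $a$, Lemma \ref{LemMany} gives $\#\mathcal C(a,q;X)\gg X^{dn-\rho+d\eps}$. As $d\geq2$ and $X$ is large, Lemma \ref{LemSpan} shows that there are $x^1,\dots,x^r\in\mathcal C(a,q;X)$ such that the integer matrix $G=(\Gamma(x^1),\dots,\Gamma(x^r))$ is non-singular. We have
$$0<|\det G|\leq C_0X^{dr}$$
for a constant $C_0\geq 1$ depending only on $f$. If $G$ has rank $r-j$ modulo $q$, then $q^j$ divides $\det G$, and $a\in A_j(q)$. Thus $a$ lies in one of the sets $A_j(q)$ with $0\leq j\leq r$ and $q^j\leq C_0X^{dr}$. Lemma \ref{LemConormal} finishes the proof.
\end{proof}

We can now prove the main estimate.

\begin{theorem}\label{ThmLevel}
Let $\kappa=c_d\,r/\rho$. For $0<\delta\leq1$ we have
$$\meas\{\alpha\in\TT^r \mid S^*(\alpha;P)\geq\delta P^n\}\ll P^{-dr+\eps}\delta^{-\kappa}.$$
\end{theorem}

\begin{proof}
Call this set $E$. We may assume that $P$ is large. Put
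$$X=\big(P^{3\eps}\delta^{-2^d}\big)^{d/\rho},$$
which is then large too. Since $\eps$ is arbitrary, it is enough to prove
\begin{equation}\label{EqGoal}
\meas E\ll X^{(2d-1)r}P^{-dr}.
\end{equation}
This is trivial if $X>P$, so let $X\leq P$. Choose a prime $q$ with
$$\tfrac12P^dX^{1-d}<q\leq P^dX^{1-d}.$$

Suppose that $\alpha$ and $\alpha'=\alpha+a/q$ both lie in $E$, where $a\in\Z^r$. Choose sums $\Sigma$ and $\Sigma'$ as in the definitions of $S^*(\alpha;P)$ and $S^*(\alpha';P)$, with data $(B,g)$ and $(B',g')$, each of modulus at least $\delta P^n/2$. Then
$$\Sigma'\,\overline{\Sigma}=\sum_{z}\ \sum_{x\in B\cap(B'-z)}e\big(\alpha'\cdot f(x+z)+g'(x+z)-\alpha\cdot f(x)-g(x)\big).$$
Only $O(P^n)$ values of $z$ contribute, and for each of them the part of degree $d$ of the phase is $(a/q)\cdot f(x)$. Hence $S^*(a/q;P)\gg\delta^2P^n$.

Since $X^{d-1}P^{-d}\leq1/q$, we have $M(a/q;X,X^{d-1}P^{-d})=T(a,q;X)$. Lemma \ref{LemWeyl} therefore gives
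$$T(a,q;X)\gg P^{-\eps}\delta^{2^d}X^{(d-1)n}=P^{2\eps}X^{(d-1)n-\rho/d}.$$
As $P$ is large and $X\leq P$, the vector $a$ is one of those counted in Proposition \ref{PropCount}.

We have shown that every coset of the subgroup $q^{-1}\Z^r/\Z^r$ of $\TT^r$ contains $O(X^{dr})$ points of $E$. Consequently
$$q^r\meas E=\int_{\TT^r}\#\{a\in\F_q^r \mid \alpha+a/q\in E\}\,d\alpha\ll X^{dr},$$
and \eqref{EqGoal} follows from the choice of $q$.
\end{proof}

\section{The asymptotic formula}\label{SecHL}

Here we deduce Theorem \ref{ThmA}. The passage from a large values estimate to the asymptotic formula follows the plan of \cite[Section 2]{RM2}. We carry it out for arbitrary degrees, in order to use it again in Section \ref{SecExt}.

Let $F$, $f$ and $w$ be as in Definition \ref{DefHL}, and let $\mathcal B$ be an admissible box. Put
$$S(\alpha)=\sum_{x\in P\mathcal B\cap\Z^n}e(\alpha\cdot F(x)),\qquad S_{q,a}=\frac1{q^n}\sum_{x\bmod q}e\Big(\frac{a\cdot F(x)}q\Big),$$
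$$I(\gamma)=\int_{\mathcal B}e(\gamma\cdot f(t))\,dt,\qquad\mathfrak S=\sum_{q\geq1}\ \sideset{}{^*}\sum_aS_{q,a},\qquad\mathfrak J=\int_{\R^R}I(\gamma)\,d\gamma.$$
The starred sum runs over $a\in(\Z/q\Z)^R$ with $\gcd(q,a_1,\dots,a_R)=1$. Let $\mathfrak M(Q)$ be the set of $\alpha\in\TT^R$ for which there are $1\leq q\leq Q$ and $a\in\Z^R$ with $|\alpha_i-a_i/q|\leq QP^{-d_i}$ for all $i$. Let $\mathfrak m(Q)$ be its complement.

\begin{proposition}\label{PropHL}
Suppose that there are $\kappa\in(0,1)$ and $\lambda>0$ such that, for every admissible box,
\begin{itemize}
\item[(a)] $\meas\{\alpha \mid |S(\alpha)|\geq\delta P^n\}\ll P^{-w+\eps}\delta^{-\kappa}$ for $0<\delta\leq1$;
\item[(b)] $S(\alpha)\ll P^{n+\eps}Q^{-\lambda}$ for $1\leq Q\leq P$ and $\alpha\in\mathfrak m(Q)$.
\end{itemize}
Then $F$ satisfies the Hardy--Littlewood formula.
\end{proposition}

\begin{proof}
Since $S(\alpha)\ll P^n$, the bound (a) holds for all $\delta>0$. Integrating it over the range of $\delta$ allowed by (b), we obtain
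\begin{equation}\label{EqMinor}
\int_{\mathfrak m(Q)}|S(\alpha)|\,d\alpha\ll P^{n-w+\eps}Q^{-\lambda(1-\kappa)}\qquad(1\leq Q\leq P).
\end{equation}
If $q\leq P$ and $\alpha_i=a_i/q+\gamma_iP^{-d_i}$, then splitting into residue classes modulo $q$ and comparing each sum with an integral gives the usual approximation
\begin{equation}\label{EqMajor}
S(\alpha)=P^nS_{q,a}I(\gamma)+O\big(qP^{n-1}(1+|\gamma|)\big).
\end{equation}

We first prove convergence. Let $Q\geq2$ and take $P=Q^{R+3}$. Two distinct rational points of $\TT^R$ with denominators at most $2Q$ are at distance at least $1/(4Q^2)$, which exceeds $3QP^{-2}$.

For the series we use the box $[0,1]^n$ and choose $c\in(0,1)$ so that $|I(\gamma)|\geq1/2$ when $|\gamma|\leq c$. The neighbourhoods $|\gamma|\leq c$ of the reduced fractions $a/q$ with $Q<q\leq2Q$ are disjoint and lie in $\mathfrak m(Q)$. By \eqref{EqMajor} and \eqref{EqMinor} there is $\eta_0>0$ with
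$$\sum_{Q<q\leq2Q}\ \sideset{}{^*}\sum_a|S_{q,a}|\ll P^{w-n}\int_{\mathfrak m(Q)}|S(\alpha)|\,d\alpha+\frac{Q^{R+2}}P\ll Q^{-\eta_0}.$$
For the integral we use the box $\mathcal B$ and $q=1$. The points $(\gamma_iP^{-d_i})_i$ with $Q<|\gamma|\leq2Q$ lie in $\mathfrak m(Q)$, so
$$\int_{Q<|\gamma|\leq2Q}|I(\gamma)|\,d\gamma\ll P^{w-n}\int_{\mathfrak m(Q)}|S(\alpha)|\,d\alpha+\frac{Q^{R+1}}P\ll Q^{-\eta_0}.$$
Hence $\mathfrak S$ and $\mathfrak J$ converge absolutely, and their tails beyond $Q$ are $O(Q^{-\eta_0})$.

Now let $P$ be large and $Q=P^{1/(2R+4)}$. The number of zeros of $F$ in $P\mathcal B$ is $\int_{\TT^R}S(\alpha)\,d\alpha$. The boxes that make up $\mathfrak M(Q)$ are disjoint, and \eqref{EqMajor} gives
$$\int_{\mathfrak M(Q)}S(\alpha)\,d\alpha=P^{n-w}\Big(\mathfrak S\,\mathfrak J+O\big(Q^{-\eta_0}+Q^{2R+3}P^{-1}\big)\Big).$$
Together with \eqref{EqMinor} this proves the asymptotic formula.

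It remains to check positivity. By multiplicativity, $\mathfrak S$ is the absolutely convergent product of the densities
$$\lim_{k\to\infty}p^{-k(n-R)}\#\{x\bmod p^k \mid F(x)\equiv0\bmod p^k\}.$$
By Hensel's lemma such a density is positive when $F$ has a non-singular zero in $\Z_p^n$. The function $I$ is the Fourier transform of the image under $f$ of Lebesgue measure on $\mathcal B$. As $I$ is integrable, this image has a continuous density, whose value at $0$ is $\mathfrak J$. By the implicit function theorem this value is positive when $f$ has a non-singular zero in the interior of $\mathcal B$.
\end{proof}

\begin{theorem}\label{ThmMain}
Let $F_1,\dots,F_r$ be integer polynomials of degree $d\geq2$ with leading forms $f$. If $\rho(f)>c_d\,r$, then $F$ satisfies the Hardy--Littlewood formula.
\end{theorem}

\begin{proof}
We have $|S(\alpha)|\leq S^*(\alpha;P)$. Condition (a) of Proposition \ref{PropHL} holds by Theorem \ref{ThmLevel}, with $\kappa=c_d\,r/\rho(f)<1$. Condition (b) holds by Lemma \ref{LemPoint}.
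\end{proof}

\begin{corollary}\label{CorH}
There is a constant $c'_d$ such that the conclusion of Theorem \ref{ThmMain} holds whenever $h(f)>c'_d\,r$.
\end{corollary}

\begin{proof}
Baily and Lampert \cite{BL} proved that there is a constant $A_d$ such that $h(g)\leq A_d\rk(g)$ for every rational form $g$ of degree $d$. Applying this to the forms $b\cdot f$, we see that $c'_d=A_dc_d$ works.
\end{proof}

\section{Number fields and differing degrees}\label{SecExt}

We finish with the proofs of Theorems \ref{ThmB} and \ref{ThmC}. Restriction of scalars also gives the examples showing that Theorem \ref{ThmA} has the right order of growth.

\subsection{Number fields}
Let $K$ be a number field of degree $m$ with integral basis $\omega_1,\dots,\omega_m$. We use this basis to identify $\mathcal O_K^n$ with $\Z^{mn}$. Given forms $f_1,\dots,f_r$ of degree $d$ over $K$, which we scale to have coefficients in $\mathcal O_K$, let $\tilde f$ be the system of the $mr$ integer forms $\operatorname{Tr}_{K/\Q}(\omega_kf_i(x))$ in $mn$ variables. The integer zeros of $\tilde f$ are the zeros of $f$ in $\mathcal O_K^n$.

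\begin{lemma}\label{LemRes}
We have $\rho(\tilde f)=m\cdot\min\{\rk(b\cdot f) \mid b\in K^r\setminus\{0\}\}$.
\end{lemma}

\begin{proof}
The non-trivial rational combinations of $\tilde f$ are the forms $\operatorname{Tr}_{K/\Q}(b\cdot f)$ with $b\in K^r\setminus\{0\}$. Over $\CC$, an invertible linear change of variables turns such a form into $\sum_\tau\tau(b\cdot f)(x_\tau)$, where $\tau$ runs over the $m$ embeddings of $K$ and the $x_\tau$ are disjoint sets of variables. Its singular locus is the product of those of the summands, and all the summands have the same rank.
\end{proof}

\begin{theorem}\label{ThmNF}
Suppose that $\rk(b\cdot f)>c_d\,r$ for all $b\in K^r\setminus\{0\}$. Then $\tilde f$ satisfies the Hardy--Littlewood formula, so that
$$\#\{x\in\mathcal O_K^n\cap P\mathcal B \mid f(x)=0\}=\mathfrak S\,\mathfrak J\,P^{m(n-dr)}+O(P^{m(n-dr)-\eta}).$$
If $f$ has a non-singular zero over every completion of $K$, then it has a non-trivial zero over $K$.
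\end{theorem}

\begin{proof}
By Lemma \ref{LemRes} we have $\rho(\tilde f)>c_d\,mr$, so Theorem \ref{ThmMain} applies to $\tilde f$. Non-singular zeros of $f$ over the completions of $K$ give non-singular zeros of $\tilde f$ over $\R$ and over every $\Q_p$. By homogeneity we may take the $p$-adic ones integral and the real one in the interior of an admissible box. Then $\mathfrak S\,\mathfrak J>0$. Since $n>dr$, the number of zeros tends to infinity with $P$.
\end{proof}

\begin{proposition}\label{PropSharp}
For all $d\geq2$ and $r\geq1$ there is a system of $r$ integer forms of degree $d$, with rational rank $2(d-1)r$ and $h$-invariant at least $(d-1)r$, which does not satisfy the Hardy--Littlewood formula.
\end{proposition}

\begin{proof}
Take a number field of degree $r$ and the single form $f=\sum_{i=1}^{d-1}(x_i^d-y_i^d)$. By Lemma \ref{LemRes}, $\rho(\tilde f)=2(d-1)r$. A sum of $h$ products is singular where all $2h$ factors vanish, so $h(\tilde f)\geq\rho(\tilde f)/2$. For the unit cube, the zeros with $x=y$ number $\gg P^{(d-1)r}$, while the formula would give $O(P^{(d-2)r})$ zeros.
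\end{proof}

\subsection{Differing degrees}
For $2\leq d\leq D$, let $F^{(d)}$ be a system of $r_d\geq0$ integer polynomials of degree $d$, with leading forms $f^{(d)}$. When $r_d>0$ we write $\rho_d=\rho(f^{(d)})$, and we denote by $S_d^*$, $\lambda_d$ and $\kappa_d$ the quantities attached to $f^{(d)}$ in Sections \ref{SecPre} and \ref{SecLevel}. We write $\alpha=(\alpha_2,\dots,\alpha_D)$ with $\alpha_d\in\TT^{r_d}$. Following Schmidt \cite{Schmidt}, we treat the degrees from the highest downwards.

\begin{theorem}\label{ThmMixed}
There is a constant $C(D)$ such that, if
$$\rho_d\geq C(D)\,r_d\,(1+r_2+\dots+r_{d-1})$$
for every $d$ with $r_d>0$, then $(F^{(2)},\dots,F^{(D)})$ satisfies the Hardy--Littlewood formula.
\end{theorem}

\begin{proof}
We verify the hypotheses of Proposition \ref{PropHL}. Fix $\eps>0$, let $P$ be large and $0<\delta\leq1$, and put $\Delta=P^\eps/\delta$. Let $Q_{D+1}=1$. If $r_d=0$ let $Q_d=Q_{d+1}$, and otherwise let
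$$H_d=\Delta^{2/\lambda_d},\qquad Q_d=(Q_{d+1}^2H_d)^D.$$
Note that $H_d\geq2$. We call $\alpha$ \emph{$d$-major} if there is a positive integer $q\leq Q_d$ with $\|q\alpha_k\|\leq Q_dP^{-k}$ for all $k\geq d$. Every $\alpha$ is $(D+1)$-major.

Suppose that $|S(\alpha)|\geq\delta P^n$, that $\alpha$ is $(d+1)$-major and that $r_d>0$. Let $q$ be the least integer witnessing that $\alpha$ is $(d+1)$-major; it depends only on the $\alpha_k$ with $k>d$. Put $L=P/Q_{d+1}^2$.

\smallskip
\textbf{Claim:} If $L\geq2$, then $S_d^*(q^d\alpha_d;L)\gg\delta L^n$.
\smallskip

For $k>d$ write $\alpha_k=a_k/q+\beta_k$ with $|\beta_k|\leq Q_{d+1}P^{-k}$. Since $qL\leq P$, we can partition $P\mathcal B\cap\Z^n$ into $O((P/L)^n)$ sets $\{x_0+qy \mid y\in B\cap\Z^n\}$, where $x_0\in\Z^n$, $|x_0|\leq P$ and $B\subseteq[0,L]^n$ is a box. On such a set, $e(a_k\cdot F^{(k)}/q)$ is constant for $k>d$. The partial derivatives of order $s\geq1$ of
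$$\varphi(y)=\sum_{k>d}\beta_k\cdot F^{(k)}(x_0+qy)$$
are $\ll Q_{d+1}(q/P)^s\leq L^{-s}$. The rest of the phase is $q^d\alpha_d\cdot f^{(d)}(y)$ plus terms of lower degree. Removing $e(\varphi(y))$ by partial summation, we find that each set contributes $O(S_d^*(q^d\alpha_d;L))$ to $S(\alpha)$. This proves the claim.

We next show that $\alpha$ is $d$-major. If $L<H_d$, then $Q_d\geq P^D$ and there is nothing to prove. Otherwise apply Lemma \ref{LemPoint} to $q^d\alpha_d$, with $L$ and $H_d$ in place of $P$ and $Q$. Its second alternative and the claim would give $\delta\ll P^\eps\Delta^{-2}=P^{-\eps}\delta^2$, which is false for large $P$. So there is $q'\leq H_d$ with $\|q'q^d\alpha_d\|\leq H_dL^{-d}$, and the integer $q'q^d$ shows that $\alpha$ is $d$-major. By descending induction, every $\alpha$ with $|S(\alpha)|\geq\delta P^n$ is $d$-major for all $d$.

Multiplication by $q^d$ preserves the measure on $\TT^{r_d}$. By the claim and Theorem \ref{ThmLevel}, once the $\alpha_k$ with $k>d$ are fixed, $\alpha_d$ is confined to a set of measure
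$$\ll P^\eps L^{-dr_d}\delta^{-\kappa_d}\leq P^{-dr_d+\eps}\,Q_{d+1}^{2dr_d}\,\Delta^{\kappa_d}.$$
This bound is trivially valid when $L<2$.

Put $\theta_d=r_d/\rho_d$, with $\theta_d=0$ if $r_d=0$. Both $\kappa_d$ and $1/\lambda_d$ are $O_D(\theta_d)$, and hence $\log Q_d\ll_D(\theta_d+\dots+\theta_D)\log\Delta$, where these constants depend only on $D$. Moreover
$$\sum_d\Big(\theta_d+r_d\sum_{k>d}\theta_k\Big)=\sum_k\theta_k(1+r_2+\dots+r_{k-1})\leq\frac D{C(D)}.$$
If $C(D)$ is large enough, it follows that $Q_2\leq\Delta$ and, by Fubini's theorem, that
$$\meas\{\alpha \mid |S(\alpha)|\geq\delta P^n\}\ll P^{-w+D\eps}\Delta^{1/2}.$$
This is (a) with $\kappa=1/2$. Finally, $|S(\alpha)|\geq\delta P^n$ implies that $\alpha$ is $2$-major, and so $\alpha\in\mathfrak M(\Delta)$. Taking $\delta=P^\eps/Q$ gives (b) with $\lambda=1$, the case $Q<P^\eps$ being trivial.
\end{proof}

\end{document}
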